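\documentclass{amsart}
\usepackage{enumerate,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\calt}{{\mathcal T}}
\newcommand{\cald}{{\mathcal D}}
\newcommand{\caln}{{\mathcal N}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bdot}{\bullet}
\newcommand{\lot}{\otimes^{\mathbf L}}
\newcommand{\sfD}{{\mathsf D}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hoch}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}[defn]{Remark}
\newtheorem{sit}[defn]{}
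\theoremstyle{plain}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Finite Generation of Hochschild Cohomology]
{Finite Generation of Hochschild Cohomology Characterizes Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hochschild cohomology ring of a commutative algebra, flat and essentially of finite type
over a noetherian ring, is finitely generated if, and only if, the algebra is locally a complete intersection.
For finite dimensional local algebras that are not complete intersections we determine the exponential rate at which
generators are needed. We also exhibit a commutative Gorenstein algebra whose Hochschild cohomology
is not finitely generated even modulo nilpotence.
\end{abstract}

\maketitle
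\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}

When a commutative algebra $A$ is a complete intersection over a ring $K$, Buchweitz and Roberts \cite{BR}
obtain its Hochschild cohomology ring from a DG Clifford algebra that is written down from the
defining equations. In particular, finitely many classes of degree two generate a subalgebra over which all of the
cohomology is a finite module.

Already the smallest algebra that is not a complete intersection behaves differently. For $A=K[x,y]/(x,y)^{2}$
over a field, the cohomology groups grow exponentially, while all products of classes of positive degree
vanish \cite{Cib}.

We show here that the finiteness found in \cite{BR} occurs nowhere else: the Hochschild cohomology ring
of a flat commutative algebra is finitely generated only when the algebra is locally a complete intersection.
This holds over every noetherian base ring and in every characteristic. Commutativity is essential, since the
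quantum exterior algebras in \cite{BGMS} have finite dimensional Hochschild cohomology and infinite global dimension.

The difficulty is that complete intersections are recognized by cohomology with coefficients in a residue
field, and the residue field of a singular ring cannot be built from the ring in finitely many steps.
We bridge the two with the {\em Tate model\/} of the multiplication map $A\otimes_{K}A\to A$. Every Hochschild
class acts on that model as a {\em differential operator of finite order}, and so do the homotopies between such
actions. If the cohomology is finitely generated, it follows that the resolution of the residue field is
controlled by words of bounded length in its variables. Near the first singularity of the Poincar\'e series there are
too few such words, unless the ring is a complete intersection.

One may then hope, following Snashall and Solberg \cite{SS}, that finite generation is restored on dividing out the
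nilpotent classes. We end by showing that this fails for commutative algebras as well.

\section{Statement of Results}

\begin{sit}
\label{setup}
Let $K$ be a commutative noetherian ring and $A$ a commutative $K$--algebra that is flat and essentially
of finite type. The ring $A^{\ev}=A\otimes_{K}A$ is noetherian, and $A$--modules are $A^{\ev}$--modules through
the multiplication map $\mu\colon A^{\ev}\to A$. We write
\[
\Hoch^{\bdot}(A/K,M)=\Ext^{\bdot}_{A^{\ev}}(A,M)\,,\qquad \Hoch^{\bdot}(A/K)=\Hoch^{\bdot}(A/K,A)\,,
\]
and $\Hoch_{\bdot}(A/K,M)=\Tor_{\bdot}^{A^{\ev}}(A,M)$. These are Hochschild's groups when $A$ is
projective over $K$. The $A$--algebra $\Hoch^{\bdot}(A/K)$ is graded commutative; see
\cite[Props.~4.5 and 4.7]{BR}. It acts on $\Hoch^{\bdot}(A/K,M)$ by Yoneda product.

The algebra $A$ is a {\em complete intersection over $K$ at\/} $\fp\in\Spec A$ if the local ring
$A_{\fp}/\fq A_{\fp}$ is a complete intersection, where $\fq$ is the contraction of $\fp$ to $K$. It is
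{\em locally a complete intersection\/} over $K$ if this holds at each prime.
\end{sit}

Our main result is the following.

\begin{theorem}
\label{ThmA}
For $A$ as in {\em\ref{setup}} the following are equivalent.
\begin{enumerate}[\rm(1)]
\item $A$ is locally a complete intersection over $K$.
\item $\Hoch^{\bdot}(A/K)$ is finitely generated as an $A$--algebra.
\item $\Hoch^{\bdot}(A/K)$ is a noetherian ring.
\item $\Hoch^{\bdot}(A/K,M)$ is a noetherian $\Hoch^{\bdot}(A/K)$--module for each finitely generated $A$--module $M$.
\end{enumerate}
More precisely, if $\Hoch^{\bdot}(A/K,M)$ is noetherian over $\Hoch^{\bdot}(A/K)$ for a single finitely generated
$A$--module $M$, then $A$ is a complete intersection over $K$ at every prime in the support of $M$.
\end{theorem}

\begin{remark}
That (1) implies the other conditions is known, and we deduce it from \cite{BR}. The last assertion is also known when
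$K$ is a field and $M$ is a residue field of $A$: the Betti numbers of that field then grow polynomially, and
Gulliksen's theorem \cite{Gul} applies. To our knowledge, the implication from (2) or (3) to (1) is new even for
finite dimensional algebras over a field. It shows that for commutative algebras the finiteness conditions
used for support varieties in \cite{EHSST} follow from noetherianity of $\Hoch^{\bdot}(A/K)$ alone.

The closest earlier results are these. Avramov and Iyengar proved that the Hochschild {\em homology\/}
algebra is finitely generated only for smooth algebras \cite{AI1}, and that suitable gaps in Hochschild
cohomology imply smoothness \cite{AI2}. B\o gvad and Halperin \cite{BH} showed that the Yoneda algebra of the residue field
of a local ring is noetherian only for complete intersections. Briggs, Iyengar, Letz, and Pollitz \cite{BILP}
proved that (1) holds if, and only if, $A$ finitely builds a perfect complex of bimodules supported on the whole
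diagonal.
\end{remark}

In the finite dimensional case the failure of finite generation can be measured.

\begin{theorem}
\label{ThmB}
Let $K$ be a field and $A$ a finite dimensional commutative local $K$--algebra with residue field $K$ that is not
a complete intersection. Let $\rho<1$ be the radius of convergence of $\sum_{n}\dim_{K}\Ext^{n}_{A}(K,K)t^{n}$.
Let $g_{n}$ be the number of elements of degree $n$ in a minimal homogeneous generating set of the
$A$--algebra $\Hoch^{\bdot}(A/K)$. For each nonzero finitely generated $A$--module $M$, the series
\[
\sum_{n}\dim_{K}\Hoch_{n}(A/K,M)t^{n}\,,\quad \sum_{n}\dim_{K}\Hoch^{n}(A/K,M)t^{n}\,,\quad \sum_{n}g_{n}t^{n}
\]
all have radius of convergence $\rho$ and diverge at $t=\rho$.
\end{theorem}

The statement on homology is an algebraic counterpart of the exponential growth that Vigu\'e-Poirrier \cite{VP}
conjectured for free loop spaces.

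\begin{sit}
For a finite dimensional algebra over a field, let $\caln$ be the ideal of Hochschild cohomology that is generated by
the homogeneous nilpotent elements. Snashall and Solberg \cite{SS} conjectured that the quotient by $\caln$ is finitely
generated. Xu \cite{Xu} found a counterexample; see also \cite{Sna}. Recently Wang and Zhou \cite{WZ} obtained a
symmetric one by passing to its trivial extension. Those algebras are neither commutative nor local.
\end{sit}

\begin{theorem}
\label{ThmC}
Let $K$ be a field of characteristic zero. For the algebra
\[
A=K[x,y,z,u,v]\big/\big(x^{3},\,y^{2},\,z^{2},\,uz,\,v(z-xy),\,u^{2},\,uv,\,v^{2}\big)
\]
of dimension $24$, the ring $\Hoch^{\bdot}(A/K)/\caln$ is not finitely generated. The same holds for the
commutative local Gorenstein algebra $A\ltimes\Hom_{K}(A,K)$ of dimension $48$.
\end{theorem}

We make no claim about algebras that are not flat, nor about the conjecture of Snashall and Solberg for commutative
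algebras in positive characteristic.

\section{The Tate Model at a Point}

\begin{sit}
We write $\preccurlyeq$ for coefficientwise inequality of power series. Let $S$ be a noetherian local ring with
residue field $k$, and let $C$ be a complex whose homology modules are finitely generated and vanish in negative degrees.
Its {\em Poincar\'e series\/} is $P^{S}_{C}(t)=\sum_{i}\dim_{k}H_{i}(C\lot_{S}k)t^{i}$. If each $H_{i}(C)$ has
finite length, set $\ell_{C}(t)=\sum_{i}\length H_{i}(C)t^{i}$. Filtering $C$ by its truncations, and its homology
modules by composition series, one obtains
\begin{equation}
\label{devissage}
P^{S}_{C}(t)\preccurlyeq \ell_{C}(t)P^{S}_{k}(t)\,.
\end{equation}
\end{sit}

\begin{sit}
\label{point}
Let $A$ be as in \ref{setup} and fix $\fp\in\Spec A$. Set $\fP=\mu^{-1}(\fp)$ and
\[
(S,\fm,k)=A_{\fp}\,,\qquad R=(A^{\ev})_{\fP}\,,\qquad \overline R=R/\fm R\,,\qquad P(t)=P^{\overline R}_{k}(t)\,.
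\]
Here $R$ is a flat local $S$--algebra through the left tensor factor, and $\mu$ induces a surjection $R\to S$ of
$S$--algebras. The ring $\overline R$ is the localization of $k\otimes_{K}A$ at the kernel of
$k\otimes_{K}A\to k$. It is thus a local ring, at a point above $\fp$, of the fibre of $A$ after an extension of the ground field.
Hence $\overline R$ is a complete intersection if, and only if, $A$ is a complete intersection over $K$ at $\fp$;
see \cite[Tag 00S8]{Stacks}.

Let $\epsilon\colon\calt=R\langle X\rangle\to S$ be a Tate model \cite{Ta}, \cite[\S6]{Avr2}. It is a free
resolution of $S$ over $R$, obtained by adjoining a finite set $X_{i}$ of variables in each degree $i\geqslant1$:
exterior variables for odd $i$ and divided power variables for even $i$. We choose it so that, for each
$i\geqslant 0$, the cycles $\partial X_{i+1}$ minimally generate the $i$th homology of the kernel of
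$R\langle X_{\leqslant i}\rangle\to S$.
\end{sit}

The next lemma is a special case of a known fact on algebra retracts, used also in \cite{AI1}.

\begin{lemma}
\label{minimal}
The complex $k\otimes_{S}\calt=\overline R\langle X\rangle$ is the minimal free resolution of $k$ over $\overline R$.
Consequently, $\calt$ is minimal over $R$, and
\[
P^{R}_{S}(t)=P(t)=\prod_{|x|\ \mathrm{odd}}(1+t^{|x|})\prod_{|x|\ \mathrm{even}}(1-t^{|x|})^{-1}\,,
\]
where $x$ runs through $X$.
\end{lemma}

\begin{proof}
The kernel $C$ of $R\langle X_{\leqslant i}\rangle\to S$ is a nonnegative complex of flat $S$--modules with
$H_{j}(C)=0$ for $j<i$. So $H_{j}(k\otimes_{S}C)=0$ for $j<i$, and $H_{i}(k\otimes_{S}C)=k\otimes_{S}H_{i}(C)$.
As $k\otimes_{S}C$ is the kernel of $\overline R\langle X_{\leqslant i}\rangle\to k$, the cycles $\partial X_{i+1}$
minimally generate the $i$th homology of that kernel too. Thus $\overline R\langle X\rangle$ is the acyclic closure of
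$k$, which is minimal by the theorem of Gulliksen and Schoeller \cite[Thm.~6.3.5]{Avr2}.
\end{proof}

\begin{sit}
\label{words}
Order $X$. The $R$--module $\calt$ has a basis of monomials $x^{(\alpha)}=\prod_{x}x^{(\alpha_{x})}$, where
$\alpha=(\alpha_{x})_{x\in X}$ has finite support and $\alpha_{x}\leqslant1$ for $x$ of odd degree. Such a monomial has
{\em length\/} $|\alpha|=\sum\alpha_{x}$ and degree $\|\alpha\|=\sum\alpha_{x}|x|$.

Set $F=S\otimes_{R}\calt=S\langle X\rangle$, and let $F^{n}$ be the $S$--span of the monomials of length at least $n$.
Then $F^{m}F^{n}\subseteq F^{m+n}$. In $F$ one has $\partial x=0$ for $x\in X_{1}$, while $\partial x$ has
positive degree, and so lies in $F^{1}$, for every other variable. Therefore $F^{n}$ is a subcomplex. It is a direct
summand of the graded module $F$, and it vanishes in degrees less than $n$. Put $E(t)=\sum_{x\in X}t^{|x|}$.
The generating series for the ranks of $F/F^{n}$ is bounded coefficientwise by $(1+E(t))^{n}$.
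\end{sit}

The divergence statement in the following lemma is a version of a theorem of Anick \cite{An}. We include a proof.

\begin{lemma}
\label{escape}
Assume $\overline R$ is not a complete intersection, and let $\rho$ be the radius of convergence of $P(t)$. Then
$0<\rho<1$, the series $P(t)$ diverges at $\rho$, and for every $n\geqslant0$
\[
\lim_{t\uparrow\rho}\frac{(1+E(t))^{n}}{P(t)}=0\,.
\]
\end{lemma}

\begin{proof}
Serre's bound \cite[Prop.~4.1.4]{Avr2} gives $\rho>0$. The inequality $\rho<1$ is Avramov's theorem \cite{Avr1} that
the Betti numbers of the residue field grow exponentially over every local ring that is not a complete
intersection; see \cite[\S8.2]{Avr2}.

Write $P(t)=\sum\beta_{j}t^{j}$ and suppose $P(\rho)<\infty$. Let $G$ be the minimal resolution of $k$ over
$\overline R$, and let $\KK$ be the Koszul complex on $e$ minimal generators of the maximal ideal. Let $h$ be the total
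length of $H(\KK)$. For $n>e$ consider the minimal complex $C_{n}=\KK\otimes(G/G_{<n})$. As $G/G_{<n}$ has homology
only in degree $n$, the module $H_{i}(C_{n})$ vanishes unless $n\leqslant i\leqslant n+e$. For such $i$ one has
$H_{i}(\KK\otimes G)=0$, so $H_{i}(C_{n})$ embeds into $H_{i-1}(\KK\otimes G_{<n})$. That module has length at most
$h(\beta_{n-1-e}+\dots+\beta_{n-1})$. Since $\rho<1$,
\[
\ell_{C_{n}}(\rho)\leqslant (e+1)h\sum_{j=n-1-e}^{n-1}\beta_{j}\rho^{j}\,,
\]
and the right hand side tends to zero with growing $n$. Fix $n$ so that the polynomial $\ell=\ell_{C_{n}}$ satisfies
$\ell(\rho)<1$. By \eqref{devissage},
\[
\sum_{j\geqslant n}\beta_{j}t^{j}\preccurlyeq(1+t)^{e}\sum_{j\geqslant n}\beta_{j}t^{j}
=P^{\overline R}_{C_{n}}(t)\preccurlyeq\ell(t)P(t)\,.
\]
As $\ell(0)=0$, iteration gives $P(t)\preccurlyeq\big(\sum_{j<n}\beta_{j}t^{j}\big)/(1-\ell(t))$. The series on the
right converges at some $t>\rho$, a contradiction.

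Hence $P(t)\to\infty$ for $t\uparrow\rho$. For $0<t<\rho$, Lemma \ref{minimal} yields
\[
\log P(t)\geqslant\sum_{x\in X}\log(1+t^{|x|})\geqslant E(t)/2\,.
\]
The quotient in question is thus at most $(1+2\log P(t))^{n}/P(t)$, which tends to zero.
\end{proof}

\section{Operators of Finite Order}

We keep the notation of \ref{point} and \ref{words}. The endomorphism complex $\End_{R}(\calt)$ computes
$\Ext_{R}(S,S)$, but a general endomorphism need not respect word length in any way. We show that nothing is lost in
restricting to those that do. The operators we use are a DG version of the differential operators for divided powers in
\cite[\S4]{BO}.

\begin{sit}
\label{order}
For $x\in X$, let $D_{x}$ be the $R$--linear derivation of the graded algebra $\calt$ with
$D_{x}(x^{(j)})=x^{(j-1)}$ for $j\geqslant 1$ and $D_{x}(y^{(j)})=0$ for $y\neq x$. These derivations commute in the graded sense,
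and $D_{x}^{2}=0$ for $x$ of odd degree. The product $D^{\alpha}=\prod_{x}D_{x}^{\alpha_{x}}$ sends $x^{(\beta)}$ to
$\pm x^{(\beta-\alpha)}$ if $\beta\geqslant\alpha$, and to zero otherwise. By induction on $\|\alpha\|$, each homogeneous
$R$--linear endomorphism of $\calt$ has a unique expansion
\[
\varphi=\sum_{\alpha}a_{\alpha}D^{\alpha}\,,\qquad a_{\alpha}\in\calt\,.
\]
The sum may be infinite, but it is finite on each element of $\calt$.

Let $\cald_{r}$ be the graded module of those $\varphi$ with $a_{\alpha}=0$ for $|\alpha|>r$, the operators of
{\em order at most $r$}, and set $\cald=\bigcup_{r}\cald_{r}$. From $[D_{x},a]=D_{x}(a)$ and $[D_{x},D_{y}]=0$ one obtains
\[
\cald_{r}\cald_{s}\subseteq\cald_{r+s}\quad\text{and}\quad[\cald_{r},\cald_{s}]\subseteq\cald_{r+s-1}\,.
\]
The infinite sums cause no difficulty, because $a_{\alpha}$ depends only on the restriction of $\varphi$ to degrees up to
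$\|\alpha\|$. The differential of $\calt$ is the operator $\partial=\sum_{x}(\partial x)D_{x}$ of order at most one.
Therefore each $\cald_{r}$ is a subcomplex, and $\cald$ is a DG subalgebra, of $\End_{R}(\calt)$. An operator
in $\cald_{r}$ induces an endomorphism of $F$ that maps $F^{n+r}$ into $F^{n}$ for all $n$.
\end{sit}

\begin{proposition}
\label{quism}
The inclusion $\cald\subseteq\End_{R}(\calt)$ is a quasiisomorphism.
\end{proposition}

\begin{proof}
Composition with $\epsilon$ is a quasiisomorphism from $\End_{R}(\calt)$ to $\Hom_{R}(\calt,S)=\Hom_{S}(F,S)$. It sends
$\sum a_{\alpha}D^{\alpha}$ to the linear form $x^{(\alpha)}\mapsto\pm\epsilon(a_{\alpha})$. So it maps $\cald_{r}$
onto $\Hom_{S}(F/F^{r+1},S)$, and the kernel $\cald'_{r}$ consists of the operators of order at most $r$ with all
coefficients in the acyclic DG ideal $\Ker\epsilon$.

We claim that $\cald'_{r}$ is acyclic. One has
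\[
[\partial,aD^{\alpha}]=(\partial a)D^{\alpha}\pm a[\partial,D^{\alpha}]\,.
\]
The operator $[\partial,D^{\alpha}]$ has degree $-\|\alpha\|-1$, so its expansion involves only terms $D^{\beta}$
with $\|\beta\|>\|\alpha\|$. Now let $\varphi=\sum a_{\alpha}D^{\alpha}$ be a cycle in $\cald'_{r}$ with $a_{\alpha}=0$
for $\|\alpha\|<m$. Then $\partial a_{\alpha}=0$ for $\|\alpha\|=m$, and so $a_{\alpha}=\partial b_{\alpha}$ with
$b_{\alpha}\in\Ker\epsilon$. Set $\psi_{m}=\sum b_{\alpha}D^{\alpha}$, the sum taken over $\|\alpha\|=m$ and
$|\alpha|\leqslant r$. The cycle $\varphi-[\partial,\psi_{m}]$ has no terms with $\|\alpha\|\leqslant m$.
Continuing in this way we obtain $\psi=\sum_{j\geqslant m}\psi_{j}$ in $\cald'_{r}$ with $[\partial,\psi]=\varphi$.

Thus $\cald_{r}\to\Hom_{S}(F/F^{r+1},S)$ is a quasiisomorphism for each $r$. Since $F^{r+1}$ vanishes in degrees up to $r$,
the union of the targets is $\Hom_{S}(F,S)$. The assertion follows on passing to the union.
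\end{proof}

\begin{defn}
A complex $V$ of $R$--modules is {\em of finite order\/} if, as a graded module,
$V=\bigoplus_{j=1}^{N}\Sigma^{s_{j}}\calt$ with all $s_{j}\geqslant0$, and its differential is the sum of the
differentials of the summands and a matrix $\delta$ with entries in $\cald$ that maps each summand into the sum of the
preceding ones.
\end{defn}

\begin{lemma}
\label{cones}
Let $V$ and $V'$ be of finite order. Every morphism $V\to\Sigma V'$ in the derived category $\sfD(R)$ fits into an
exact triangle $V''\to V\to\Sigma V'\to$ with $V''$ of finite order.
\end{lemma}

\begin{proof}
As $\cald$ is a DG subalgebra, the matrices with entries in $\cald$ form a subcomplex of $\Hom_{R}(V,\Sigma V')$.
The orderings of the summands define finite filtrations on both complexes. On the subquotients the inclusion is a sum
of shifts of the one in Proposition \ref{quism}, so it is a quasiisomorphism. Since $V$ is a bounded below complex of
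free modules, the given morphism is represented by a matrix with entries in $\cald$. The desuspended cone of this chain map is
$V''=V'\oplus V$, and it is of finite order.
\end{proof}

The next result is the heart of the matter.

\begin{proposition}
\label{small}
Let $V$ be of finite order and let $M$ be a nonzero finitely generated $S$--module. If $\Ext^{i}_{R}(V,M)=0$ for
$i\gg0$, then there are integers $N$ and $m$ with
\[
P^{R}_{V}(t)\leqslant N(1+E(t))^{m}\qquad\text{for}\quad 0<t<1\,.
\]
\end{proposition}

\begin{proof}
Write $V=\bigoplus_{j=1}^{N}\Sigma^{s_{j}}\calt$ and let $r$ bound the orders of the entries of $\delta$.
Choose $n\geqslant0$ such that $\Ext^{i}_{R}(V,M)=0$ for $i\geqslant n$. Consider
\[
Y'=\bigoplus_{j=1}^{N}\Sigma^{s_{j}}F^{n+jr}\ \subseteq\ Y=S\otimes_{R}V=\bigoplus_{j=1}^{N}\Sigma^{s_{j}}F\,.
\]
By \ref{order}, and because $\delta$ lowers the index $j$, this is a subcomplex. It is a direct summand of the graded
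module $Y$, and it vanishes in degrees less than $n$.

The complex $\Hom_{S}(Y,M)=\Hom_{R}(V,M)$ has cohomology only in degrees less than $n$, whereas $\Hom_{S}(Y',M)$ has
cohomology only in degrees at least $n$. Hence the restriction map
\[
\Hom_{S}(Y,M)\longrightarrow\Hom_{S}(Y',M)
\]
is zero in $\sfD(S)$. Apply $\mathbf{R}\!\Hom_{S}(k,-)$ to it. If $I$ is an injective resolution of $M$, then
$\Hom_{S}(Y,I)$ is an injective resolution of $\Hom_{S}(Y,M)$, and
\[
\Hom_{S}(k,\Hom_{S}(Y,I))\cong\Hom_{k}(k\otimes_{S}Y,\Hom_{S}(k,I))\,,
\]
naturally in $Y$. So the induced map
\[
\Hom_{k}\big(H(k\otimes_{S}Y),\Ext_{S}(k,M)\big)\longrightarrow\Hom_{k}\big(H(k\otimes_{S}Y'),\Ext_{S}(k,M)\big)
\]
is zero. Since $M$ is nonzero and finitely generated, $\Ext_{S}(k,M)\neq0$. Therefore
$H(k\otimes_{S}Y')\to H(k\otimes_{S}Y)$ is zero, and $H(k\otimes_{R}V)=H(k\otimes_{S}Y)$ embeds into
$H(k\otimes_{S}Y/Y')$. The rank estimate in \ref{words} now gives the claim with $m=n+Nr$.
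\end{proof}

\section{Proof of Theorem \ref{ThmA}}

We begin with the last assertion. Write $H=\Hoch^{\bdot}(A/K)$, and assume that $L=\Hoch^{\bdot}(A/K,M)$ is a noetherian
$H$--module.

\subsection*{Choice of parameters}
As $H$ is graded commutative, its quotient by the annihilator of $L$ embeds into a finite sum of shifts of $L$. That
quotient is therefore a noetherian ring, and so it is generated over $A$ by finitely many homogeneous elements of
positive degree. Let $\xi_{1},\dots,\xi_{c}\in H$ be the squares of representatives of these elements. They have even
degrees $d_{j}\geqslant2$, and $L$ is a finitely generated module over the commutative noetherian ring
$H'=A[\xi_{1},\dots,\xi_{c}]$.

\subsection*{Koszul objects}
Because $A$ is flat over $K$, the derived tensor product over $A$ is defined on $\sfD(A^{\ev})$ and has unit $A$. The
morphisms $\xi\lot_{A}W\colon W\to\Sigma^{|\xi|}W$, for $\xi\in H'$, are natural in $W$ and compatible with
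suspension. They make $\Ext_{A^{\ev}}(W,M)$ into an $H'$--module in such a way that all long exact sequences are $H'$--linear.
Starting from $W_{0}=A$, choose exact triangles
\begin{equation}
\label{koszul}
W_{j}\longrightarrow W_{j-1}\xrightarrow{\ \xi_{j}\ }\Sigma^{d_{j}}W_{j-1}\longrightarrow\qquad\text{for } j=1,\dots,c\,.
\end{equation}
Up to shifts, $\Ext_{A^{\ev}}(W_{j},M)$ is an extension of the kernel of $\xi_{j}$ on $\Ext_{A^{\ev}}(W_{j-1},M)$
by its cokernel. By induction, $\Ext_{A^{\ev}}(W_{c},M)$ is finitely generated over $H'$ and annihilated by a power of
each $\xi_{j}$. Hence
\begin{equation}
\label{bounded}
\Ext^{i}_{A^{\ev}}(W_{c},M)=0\qquad\text{for } i\gg0\,.
\end{equation}

\subsection*{Localization}
Let $\fp$ be in the support of $M$, and suppose that $A$ is not a complete intersection over $K$ at $\fp$. We use the
notation of \ref{point}, with $\rho<1$ as in Lemma \ref{escape}. Localize the triangles \eqref{koszul} at $\fP$. The
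object $(W_{0})_{\fP}=S$ is represented by $\calt$. As $d_{j}\geqslant1$, Lemma \ref{cones} shows inductively that each
$(W_{j})_{\fP}$ is represented by a complex $V_{j}$ of finite order. The complex $W_{c}$ has finitely generated total homology
over the noetherian ring $A^{\ev}$, so \eqref{bounded} localizes to $\Ext^{i}_{R}(V_{c},M_{\fp})=0$ for $i\gg0$.

The Poincar\'e series $P_{j}=P^{R}_{V_{j}}$ converge for $0<t<\rho$, and $P_{0}=P$ by Lemma \ref{minimal}. The exact
sequences
\[
H_{i}(k\otimes_{R}V_{j})\longrightarrow H_{i}(k\otimes_{R}V_{j-1})\longrightarrow H_{i-d_{j}}(k\otimes_{R}V_{j-1})
\]
give $(1-t^{d_{j}})P_{j-1}(t)\leqslant P_{j}(t)$ in that range. Together with Proposition \ref{small} this yields
\[
0<\prod_{j=1}^{c}(1-\rho^{d_{j}})\leqslant\prod_{j=1}^{c}(1-t^{d_{j}})\leqslant\frac{P_{c}(t)}{P(t)}
\leqslant N\,\frac{(1+E(t))^{m}}{P(t)}
\]
for $0<t<\rho$. By Lemma \ref{escape} the right hand side tends to zero for $t\uparrow\rho$. This contradiction proves
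the last assertion of the theorem. For $M=A$ it gives (3)$\Rightarrow$(1).

\subsection*{The remaining implications}
The implications (2)$\Rightarrow$(3) and (4)$\Rightarrow$(3) are clear. Assume (1). By \cite[Tag 00SK]{Stacks},
$\Spec A$ is covered by finitely many open sets $\Spec A_{g}$, where $A_{g}$ is a localization of a flat $K$--algebra
$B=K[x_{1},\dots,x_{n}]/(f_{1},\dots,f_{b})$ defined by a Koszul--regular sequence. By \cite[Prop.~7.1]{BR}, the
multiplication map of $B$ has a Tate model with $n$ variables of degree one, $b$ variables of degree two, and no others.
The derivatives with respect to the variables of degree two are commuting chain endomorphisms of that model. They define
classes $s_{1},\dots,s_{b}\in\Hoch^{2}(B/K)$. The complex of homomorphisms from the model into $M_{g}$ is a finitely generated
module over $A_{g}[s_{1},\dots,s_{b}]$. Hence so is its cohomology, which is $\Hoch^{\bdot}(A/K,M)_{g}$.

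After multiplication with a power of $g$, the classes $s_{j}$ come from $H^{2}$. Let $H''\subseteq H$ be the
$A$--subalgebra generated by the finitely many classes so obtained from the members of the cover. It is noetherian,
and $\Hoch^{\bdot}(A/K,M)$ is finitely generated over it, since this is so on each member of the cover. This proves (4)
and, for $M=A$, also (2).\qed

\section{The Finite Dimensional Case}

We prove Theorem \ref{ThmB}. In the notation of \ref{point} one now has $R=A^{\ev}$, $S=\overline R=A$, and $k=K$.

Set $G=F\otimes_{A}M$ and $h_{j}=\dim_{K}H_{j}(G)=\dim_{K}\Hoch_{j}(A/K,M)$. By Lemma \ref{minimal} one has
$\sum h_{j}t^{j}\preccurlyeq(\dim_{K}M)P(t)$, so this series converges for $t<\rho$. It remains to show that it
diverges at $\rho$.

The subcomplex $F^{n}\otimes_{A}M$ of $G$ vanishes in degrees less than $n$. It is therefore contained in the soft
truncation $\tau_{\geqslant n}G$, whose homology is $H_{\geqslant n}(G)$. Apply $K\lot_{A}(-)$ to
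\[
F^{n}\otimes_{A}M\longrightarrow\tau_{\geqslant n}G\longrightarrow G\,.
\]
Because $F$ is minimal, the composition induces in homology the injective map
\[
(K\otimes_{A}F^{n})\otimes_{K}\Tor^{A}(K,M)\longrightarrow(K\otimes_{A}F)\otimes_{K}\Tor^{A}(K,M)\,.
\]
As $\Tor_{0}^{A}(K,M)\neq0$, it follows that $P^{A}_{F^{n}}\preccurlyeq P^{A}_{\tau_{\geqslant n}G}$. From \ref{words} and
\eqref{devissage} we get, for $0<t<\rho$,
\[
P(t)-(1+E(t))^{n}\leqslant P^{A}_{F^{n}}(t)\leqslant\Big(\sum_{j\geqslant n}h_{j}t^{j}\Big)P(t)\,.
\]
Divide by $P(t)$ and let $t\uparrow\rho$. Lemma \ref{escape} gives $\sum_{j\geqslant n}h_{j}\rho^{j}\geqslant1$ for
every $n$, so the series diverges at $\rho$.

The claim for cohomology follows, since $\Hoch^{j}(A/K,M)$ is dual to $\Hoch_{j}(A/K,\Hom_{K}(M,K))$.
Finally, $g_{n}\leqslant\dim_{K}\Hoch^{n}(A/K)$, and graded commutativity yields
\[
\sum_{n}\dim_{K}\Hoch^{n}(A/K)t^{n}\preccurlyeq(\dim_{K}A)\prod_{n\geqslant1}(1-t^{n})^{-g_{n}}\,.
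\]
If $\sum g_{n}\rho^{n}$ were finite, then the product would converge at $\rho<1$, contrary to what was just shown.\qed

\section{Trivial Extensions}

In the last two sections $K$ is a field of characteristic zero, and we omit it from the notation for Hochschild cohomology.
The exact sequence used below goes back to \cite{CMRS}, and the restriction map is studied in \cite{AGST}. The passage from a
counterexample to a symmetric one by trivial extension is taken from \cite{WZ}. We include the proofs we need.

\begin{sit}
\label{weight}
Let $B$ be a finite dimensional $K$--algebra and $M$ a finite dimensional $B$--bimodule. Grade $A=B\ltimes M$ by giving
$B$ weight $0$ and $M$ weight $1$. The Hochschild cochains of $A$ inherit a weight. An $n$--cochain of weight zero
consists of a map $B^{\otimes n}\to B$ and of maps
\[
B^{\otimes p}\otimes M\otimes B^{\otimes q}\longrightarrow M\,,\qquad p+q=n-1\,.
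\]
Retaining only the first map is a surjective homomorphism of DG algebras onto the Hochschild cochains of $B$. Its kernel
has square zero, because $M^{2}=0$. We obtain a homomorphism $\Hoch^{\bdot}(A)_{0}\to\Hoch^{\bdot}(B)$ with kernel of square
zero. Denote its image, a graded subalgebra, by $Z(M)$.

The weight zero part of $\Hoch^{\bdot}(A)/\caln$ is thus the image $\overline Z(M)$ of $Z(M)$ in $\Hoch^{\bdot}(B)/\caln$.
By Gordan's lemma, the degree zero part of a finitely generated commutative $\ZZ$--graded $K$--algebra is finitely generated.
So if $\overline Z(M)$ is not finitely generated, then neither is $\Hoch^{\bdot}(A)/\caln$.

For $\zeta\in\Hoch^{\bdot}(B)$ and a complex $N$ of left $B$--modules, write $\zeta_{N}=\zeta\lot_{B}N\in\Ext_{B}(N,N)$.
\end{sit}

\begin{lemma}
\label{trivial}
With this notation the following hold.
\begin{enumerate}[\rm(1)]
\item $Z(M\oplus M')=Z(M)\cap Z(M')$.
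\item If $\zeta\in Z(M)$ is homogeneous, then $\zeta_{M\lot_{B}N}=\pm M\lot_{B}\zeta_{N}$ for each $N$.
\item Let $\widetilde B$ be a flat deformation of $B$ over $K[\hbar]/(\hbar^{2})$. If $M$ lifts to a
$\widetilde B$--bimodule that is flat over $K[\hbar]/(\hbar^{2})$, then the class of $\widetilde B$ in $\Hoch^{2}(B)$ lies in $Z(M)$.
\item $Z(\Hom_{K}(B,K))=\Hoch^{\bdot}(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the bar resolution of $B$. Up to a shift and signs, the kernel of the map of cochain algebras in
\ref{weight} is $\Hom_{B^{\ev}}(\mathcal B\otimes_{B}M\otimes_{B}\mathcal B,M)$. Hence $Z(M)$ is the kernel of a
connecting homomorphism $\Hoch^{n}(B)\to\Ext^{n}_{B^{\ev}}(M,M)$. Extend a cocycle $\zeta$ by zero. Its coboundary has
just the two components
\[
(b_{1},\dots,b_{n},m)\mapsto\pm\zeta(b_{1},\dots,b_{n})m\,,\qquad (m,b_{1},\dots,b_{n})\mapsto\pm m\zeta(b_{1},\dots,b_{n})\,.
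\]
These represent $\pm\zeta\lot_{B}M$ and $\pm M\lot_{B}\zeta$. Both classes respect direct sum decompositions of $M$, which
gives (1). Tensoring their relation with $N$ gives (2).

In (3), the algebra $\widetilde B\ltimes\widetilde M$ is a graded deformation of $A$. Its class has weight zero and
restricts to that of $\widetilde B$.

For (4), set $M=\Hom_{K}(B,K)$. The invariant form $\langle(b,\lambda),(b',\lambda')\rangle=\lambda(b')+\lambda'(b)$
identifies an $n$--cochain $f$ of $A$ with the multilinear form $\langle a_{0},f(a_{1},\dots,a_{n})\rangle$.
The cochains of weight zero correspond to the forms that vanish on homogeneous arguments unless exactly one of these lies in $M$.
Restriction to $B$ retains the values with $a_{0}\in M$. The cyclic forms, those invariant under signed rotation of the
arguments, constitute a subcomplex \cite[\S2.4]{Lod}. A cyclic form of weight zero is determined by its values with $a_{0}\in M$,
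and these may be prescribed freely. So restriction maps that subcomplex isomorphically onto the cochains of $B$.
\end{proof}

\section{Cohomology Modulo Nilpotence}

\begin{sit}
\label{ex}
The algebra in Theorem \ref{ThmC} is $A=B\ltimes(M_{0}\oplus M_{1})$, where
\[
B=K[x,y,z]/(x^{3},y^{2},z^{2})\,,\qquad M_{0}=B/(z)\,,\qquad M_{1}=B/(z-xy)\,.
\]
Write $B=B_{1}\otimes B_{2}\otimes B_{3}$, with one factor for each variable. Both modules are free of rank one over
$B_{1}\otimes B_{2}$, so $\dim_{K}A=12+6+6$.

The computation for one variable in \cite[\S8]{BR} reads
\[
\Hoch^{\bdot}\big(K[w]/(w^{d})\big)=K[w,\tau,s]/(w^{d},\,w^{d-1}\tau,\,w^{d-1}s,\,\tau^{2})\qquad\text{for } d\geqslant2\,.
\]
Here $\tau=w\,\partial/\partial w$ has degree one, and $s$ is the class of the deformation $w^{d}=\hbar$.
On the module $K$, the classes $w$ and $\tau$ act as zero, while $s$ acts as the periodicity operator of the minimal
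resolution, which is not nilpotent.

By the K\"unneth formula, $\Hoch^{\bdot}(B)$ is the tensor product of three such rings, with generators $x,y,z$ and
$\tau_{i},s_{i}$ for $i=1,2,3$. It acts factorwise on tensor products of $B_{i}$--modules. In particular,
$\Hoch^{\bdot}(B)/\caln=K[s_{1},s_{2},s_{3}]$, and the action on $K$ embeds this ring into $\Ext_{B}(K,K)$. The element
$a_{1}s_{1}+a_{2}s_{2}+a_{3}s_{3}$ is the class of the deformation
\begin{equation}
\label{deform}
x^{3}=\hbar a_{1}\,,\qquad y^{2}=\hbar a_{2}\,,\qquad z^{2}=\hbar a_{3}\,.
\end{equation}

Give $x,y,z$ the multidegrees $(1,0),(0,1),(1,1)$. The $\tau_{i}$ then have multidegree $(0,0)$, and $s_{1},s_{2},s_{3}$
have multidegrees $(-3,0),(0,-2),(-2,-2)$. As $M_{0}$ and $M_{1}$ are graded, so is $Z=Z(M_{0})\cap Z(M_{1})$.
\end{sit}

\begin{proposition}
\label{image}
The image $\overline Z$ of $Z$ in $K[s_{1},s_{2},s_{3}]$ is $K+s_{1}K[s_{1},s_{2}]$.
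\end{proposition}

\begin{proof}
The module $M_{0}$ lifts to the deformation \eqref{deform} for $(a_{1},a_{2},a_{3})$ equal to $(1,0,0)$ or $(0,1,0)$. The
module $M_{1}$ lifts for $(1,0,0)$ and for $(0,1,x^{2})$. Indeed, in each case the third equation follows from the first two on
substituting $z=0$, respectively $z=xy$. By Lemma \ref{trivial}(3),
\[
s_{1},\ s_{2}\in Z(M_{0})\qquad\text{and}\qquad s_{1},\ s_{2}+x^{2}s_{3}\in Z(M_{1})\,.
\]
Since $x^{2}s_{1}=0$, one has $s_{1}^{a}(s_{2}+x^{2}s_{3})^{n}=s_{1}^{a}s_{2}^{n}$ for $a\geqslant1$ and $n\geqslant0$.
All these monomials therefore lie in $Z$.

Next let $\zeta\in Z(M_{0})$ be homogeneous, and take $N=K\otimes K\otimes B_{3}$. Then $M_{0}\lot_{B}N=K$, and the functor
$M_{0}\lot_{B}(-)$ maps
\[
\Ext_{B}(N,N)=\Ext_{B_{1}}(K,K)\otimes\Ext_{B_{2}}(K,K)\otimes B_{3}
\]
into $\Ext_{B_{1}}(K,K)\otimes\Ext_{B_{2}}(K,K)\otimes1$. By Lemma \ref{trivial}(2), the class $\zeta_{K}$ lies in that subspace.
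Thus $\overline Z\subseteq K[s_{1},s_{2}]$. Distinct monomials in $s_{1},s_{2}$ have distinct multidegrees, so $\overline Z$ is
spanned by monomials. It remains to show that $s_{2}^{n}\notin\overline Z$ for $n\geqslant1$.

Suppose $\zeta\in Z$ maps to $s_{2}^{n}$. We may assume that $\zeta$ has cohomological degree $2n$ and multidegree $(0,-2n)$.
Add the cohomological degree of a class to the second entry of its multidegree. The result is zero for $\zeta$ and for $x,s_{2},s_{3}$,
and it is positive for all other generators. So $\zeta$ is a linear combination of monomials $x^{a}s_{2}^{n-l}s_{3}^{l}$, and the
first entry of the multidegree forces $a=2l$. As $x^{3}=0$,
\[
\zeta=s_{2}^{n}+c\,\omega\qquad\text{with}\quad\omega=x^{2}s_{2}^{n-1}s_{3}\quad\text{and}\quad c\in K\,.
\]
Now $s_{2}^{n}$ lies in $Z(M_{0})$, and $(s_{2}+x^{2}s_{3})^{n}=s_{2}^{n}+n\omega$ lies in $Z(M_{1})$. Hence $c\,\omega\in Z(M_{0})$
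and $(c-n)\omega\in Z(M_{1})$. Because $n\neq0$ in $K$, it follows that $\omega\in Z(M_{i})$ for $i=0$ or $i=1$.

To rule this out, take $N=B/(y)=B_{1}\otimes K\otimes B_{3}$. The class $s_{3}$ acts as zero on the free module $B_{3}$, so
$\omega_{N}=0$. On the other hand, $M_{i}$ is free over $B_{2}$, whence
\[
M_{i}\lot_{B}N\simeq M_{i}/yM_{i}=B/(y,z)=B_{1}\otimes K\otimes K
\]
for both values of $i$. On this module $\omega$ acts as the nonzero element $x^{2}\otimes s_{2}^{n-1}\otimes s_{3}$ of
$B_{1}\otimes\Ext_{B_{2}}(K,K)\otimes\Ext_{B_{3}}(K,K)$. This contradicts Lemma \ref{trivial}(2).
\end{proof}

\subsection*{Proof of Theorem \ref{ThmC}}
By Lemma \ref{trivial}(1) and Proposition \ref{image}, one has
$\overline Z(M_{0}\oplus M_{1})=K+s_{1}K[s_{1},s_{2}]$. This algebra is not finitely generated, as the
monomials $s_{1}s_{2}^{n}$ are linearly independent modulo products of elements of positive degree. By \ref{weight},
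$\Hoch^{\bdot}(A)/\caln$ is not finitely generated either.

The algebra $A'=A\ltimes\Hom_{K}(A,K)$ is commutative, local, and symmetric, hence Gorenstein. By Lemma \ref{trivial}(4),
the weight zero part of $\Hoch^{\bdot}(A')/\caln$ is $\Hoch^{\bdot}(A)/\caln$. A second application of \ref{weight} completes the
proof.\qed

\begin{remark}
The example depends on the characteristic. Over a field of characteristic $p>0$ one has $(s_{2}+x^{2}s_{3})^{p}=s_{2}^{p}$, so
that $s_{2}^{p}$ belongs to $Z$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{An}
{Anick, D.~J.:} \textit{The smallest singularity of a Hilbert series}.
Math.~Scand. \textbf{51} (1982), 35--44.

\bibitem{AGST}
{Assem, I.; Gatica, M.~A.; Schiffler, R.; Taillefer, R.:}
\textit{Hochschild cohomology of relation extension algebras}.
J.~Pure Appl.~Algebra \textbf{220} (2016), 2471--2499.

\bibitem{Avr1}
{Avramov, L.~L.:} \textit{Local algebra and rational homotopy}.
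Ast\'erisque \textbf{113--114} (1984), 15--43.

\bibitem{Avr2}
{Avramov, L.~L.:} \textit{Infinite free resolutions}.
Six lectures on commutative algebra, 1--118, Progr.~Math. \textbf{166}, Birkh\"auser, Basel, 1998.

\bibitem{AI1}
{Avramov, L.~L.; Iyengar, S.:} \textit{Finite generation of Hochschild homology algebras}.
Invent.~Math. \textbf{140} (2000), 143--170.

\bibitem{AI2}
{Avramov, L.~L.; Iyengar, S.:} \textit{Gaps in Hochschild cohomology imply smoothness for commutative algebras}.
Math.~Res.~Lett. \textbf{12} (2005), 789--804.

\bibitem{BO}
{Berthelot, P.; Ogus, A.:} \textit{Notes on crystalline cohomology}.
Princeton University Press, 1978.

\bibitem{BH}
{B\o gvad, R.; Halperin, S.:} \textit{On a conjecture of Roos}.
Algebra, algebraic topology and their interactions, 120--127, Lecture Notes in Math. \textbf{1183}, Springer, 1986.

\bibitem{BILP}
{Briggs, B.; Iyengar, S.~B.; Letz, J.~C.; Pollitz, J.:}
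\textit{Locally complete intersection maps and the proxy small property}. arXiv:2007.08562.

\bibitem{BGMS}
{Buchweitz, R.-O.; Green, E.~L.; Madsen, D.; Solberg, \O.:}
\textit{Finite Hochschild cohomology without finite global dimension}.
Math.~Res.~Lett. \textbf{12} (2005), 805--816.

\bibitem{BR}
{Buchweitz, R.-O.; Roberts, C.:}
\textit{The multiplicative structure on Hochschild cohomology of a complete intersection}.
J.~Pure Appl.~Algebra \textbf{219} (2015), 402--428; arXiv:1401.2170.

\bibitem{Cib}
{Cibils, C.:} \textit{Hochschild cohomology algebra of radical square zero algebras}.
Algebras and modules II, 93--101, CMS Conf.~Proc. \textbf{24}, Amer.~Math.~Soc., 1998.

\bibitem{CMRS}
{Cibils, C.; Marcos, E.; Redondo, M.~J.; Solotar, A.:}
\textit{Cohomology of split algebras and of trivial extensions}.
Glasg.~Math.~J. \textbf{45} (2003), 21--40.

\bibitem{EHSST}
{Erdmann, K.; Holloway, M.; Snashall, N.; Solberg, \O.; Taillefer, R.:}
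\textit{Support varieties for selfinjective algebras}.
$K$-Theory \textbf{33} (2004), 67--87.

\bibitem{Gul}
{Gulliksen, T.~H.:} \textit{On the deviations of a local ring}.
Math.~Scand. \textbf{47} (1980), 5--20.

\bibitem{Lod}
{Loday, J.-L.:} \textit{Cyclic homology}.
Grundlehren Math.~Wiss. \textbf{301}, Springer, 1992.

\bibitem{Sna}
{Snashall, N.:} \textit{Support varieties and the Hochschild cohomology ring modulo nilpotence}. arXiv:0811.4506.

\bibitem{SS}
{Snashall, N.; Solberg, \O.:} \textit{Support varieties and Hochschild cohomology rings}.
Proc.~London Math.~Soc.~(3) \textbf{88} (2004), 705--732.

\bibitem{Stacks}
{The Stacks Project Authors:} \textit{The Stacks Project}. \url{https://stacks.math.columbia.edu}.

\bibitem{Ta}
{Tate, J.:} \textit{Homology of Noetherian rings and local rings}.
Illinois J.~Math. \textbf{1} (1957), 14--27.

\bibitem{VP}
{Vigu\'e-Poirrier, M.:} \textit{Homotopie rationnelle et croissance du nombre de g\'eod\'esiques ferm\'ees}.
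Ann.~Sci.~\'Ecole Norm.~Sup.~(4) \textbf{17} (1984), 413--431.

\bibitem{WZ}
{Wang, K.; Zhou, G.:} \textit{A symmetric counterexample to the Snashall--Solberg conjecture}.
Preprint 2026, arXiv:2608.17706.

\bibitem{Xu}
{Xu, F.:} \textit{Hochschild and ordinary cohomology rings of small categories}.
Adv.~Math. \textbf{219} (2008), 1872--1893.

\end{thebibliography}
\end{document}
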